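# A relative bilinear Weyl inequality and quasipolynomial bounds for polynomial corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le d_1<d_2$ be integers. We prove that, for some $c>0$ and all large $N$, every subset of $\{1,\dots,N\}^2$ of density at least $\exp(-(\log N)^c)$ contains a configuration
$$(x,y),\quad (x+n^{d_1},y),\quad (x,y+n^{d_2}),\qquad n\ge1.$$
The best previous bound was polylogarithmic, even for $(d_1,d_2)=(1,2)$. The main tool is a relative form of the bilinear case of the Weyl inequality of Kosz, Mirek, Peluse, Wan and Wright. In it, counting measure is replaced by a sparse measure carried by the set, and the constants do not depend on the density.

## 1. Introduction

### 1.1. A brief history

By the polynomial Szemerédi theorem of Bergelson and Leibman [BL], every subset of $\mathbb Z^2$ of positive upper density contains a *polynomial corner*
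$$(x,y),\quad (x+n^{d_1},y),\quad (x,y+n^{d_2}),\qquad n\in\mathbb Z_+ .\tag{1.1}$$
Their proof is ergodic and gives no bounds. Gowers [G] raised the problem of making their theorem quantitative.

In one dimension, Peluse and Prendiville [PP] proved that subsets of $[N]=\{1,\dots,N\}$ lacking $x,x+n,x+n^2$ have density $O((\log N)^{-c})$. Longer progressions with distinct degrees were treated by Peluse [P] and by Shao and Wang [SW]. For the pattern $x,x+n^2$, Green and Sawhney [GS] obtained the density bound $\exp(-c\sqrt{\log N})$, and a power saving is given in [O].

In the plane, Jaber, Liu, Lovett, Ostuni and Sawhney [JLLOS] proved a quasipolynomial bound for linear corners, $d_1=d_2=1$. For $(d_1,d_2)=(1,2)$, Peluse, Prendiville and Shao [PPS] obtained the density bound $O((\log N)^{-c})$. Guo, Miao and Zhan [GMZ] recently extended this polylogarithmic bound to higher dimensions. The exponent $c$ is small, so these results do not reach, for example, sets as sparse as the pairs of primes. This leaves the following question.

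**Question 1.2.** Let $1\le d_1<d_2$. Do sets lacking (1.1) obey a quasipolynomial density bound, as sets lacking linear corners do?

We show that they do.

### 1.2. Statement of the main results

**Theorem 1.3.** *Let $1\le d_1<d_2$ be integers. There is $c=c(d_1,d_2)>0$ such that the following holds. Let $k\in\mathbb Z_+$ and $v_1,v_2\in\mathbb Z^k$, and let $N$ be sufficiently large in terms of these data. Then every $A\subseteq[N]^k$ with*
$$|A|\ge N^k\exp\big(-(\log N)^c\big)$$
*contains points $z$, $z+n^{d_1}v_1$, $z+n^{d_2}v_2$ with $n\in\mathbb Z_+$. In particular, when $k=2$, the set $A$ contains a corner (1.1).*

This is a consequence of the following counting theorem.

**Theorem 1.4.** *Let $1\le d_1<d_2$ be integers. There is $C=C(d_1,d_2)$ such that the following holds for all $L\ge2$ and all integers $M_0\ge\exp(L^C)$. If $A\subseteq[M_0^{d_1}]\times[M_0^{d_2}]$ has density at least $e^{-L}$, then $A$ contains at least $\exp(-L^C)M_0^{d_1+d_2+1}$ corners (1.1).*

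We record some consequences.

1. Every subset of positive relative density in the pairs of primes contains a corner (1.1). Only Chebyshev's estimate is needed.
2. If $A\subseteq\mathbb Z_+^2$ and $\sum_{z\in A}|z|^{-2}=\infty$, then $A$ contains a corner (1.1). Indeed, otherwise the $j$-th dyadic annulus contributes $O(\exp(-(j/2)^c))$ to the sum.
3. For some $C'$, every colouring of $[N]^2$ with $r\ge2$ colours has a monochromatic corner (1.1) once $N\ge\exp((\log 2r)^{C'})$.

### 1.3. The circle method relative to a sparse measure

The key idea in the work of Kosz, Mirek, Peluse, Wan and Wright [KMPWW] on pointwise ergodic theorems is a multilinear Weyl inequality. An average over polynomial corners gains a factor $Q^{-c_0}$ if one of its inputs has no Fourier mass, in the relevant direction, near the fractions with denominator at most $Q$. They apply this on the minor arcs, and then again on each dyadic level of the major arcs.

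We follow the same plan. For a set of density $\alpha$, however, the main term is a power of $\alpha$, so the gain $Q^{-c_0}$ is useful only when $Q\ge\alpha^{-C}$. Removing all smaller denominators by passing to a subprogression costs a factor exponential in $\alpha^{-C}$, which leads to polylogarithmic bounds. We avoid this cost in three steps.

1. *Random grids* (Section 4). We pass to a box on which the density of $m\times m$ grids in $A$ is almost maximal, and choose such a grid at random. Given the rest of the grid, each coordinate is then well spread among arithmetic progressions.
2. *A large sieve inequality* (Section 3). Spread densities obey the large sieve inequality with a loss of only $Q^{\varepsilon}$. Hence any one coordinate of the grid may be replaced by a uniform variable in a suitable major arc expression; see Proposition 4.6.
3. *A relative Weyl inequality* (Section 5). We replace both coordinates of a point of the grid by uniform variables, one after the other, and then apply [KMPWW]. The result is a gain $Q^{-c_1}$ with no dependence on $\alpha$; see Theorem 5.1.

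Several ingredients come from earlier work. Grid norms were used for density increments by Kelley, Lovett and Meka [KLoM] and in [JLLOS]. Section 3 is a variant of the arithmetic level-$d$ inequality of [GS], which rests on global hypercontractivity [KLLM, KLiM]. Replacing an input by a dual function, as we do in Lemma 5.2, is a device from [PP]. Apart from textbook facts, the only result used without proof is Theorem 2.1.

### 1.4. Final remarks and open problems

Lemma 5.2 uses the fact that each input is indexed by a single coordinate. We therefore obtain nothing for corners with three or more arms. We also do not obtain a power saving.

**Problem 1.5.** Does Theorem 1.3 extend to $z,z+n^{d_1}v_1,\dots,z+n^{d_l}v_l$ with $l\ge3$? Do sets lacking (1.1) have size $O(N^{2-c})$?

## 2. Notation and useful tools

### 2.1. Basic notation

Fix $1\le d_1<d_2$ and put $d=d_2$. Implicit constants in $\lesssim$ and $O(\cdot)$ depend only on $d_1,d_2$. We write $e(t)=e^{2\pi it}$. The functions $\tau(r)$ and $\omega(r)$ count the divisors and the prime divisors of $r$, and we use the divisor bound freely.

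The symbol $\mathbb E$ denotes a uniform average. We identify $\mathbb Z_N=\mathbb Z/N\mathbb Z$ with $[N]$, and use normalized norms and inner products on it. The *spectrum* of a function $f$ on $\mathbb Z_N$, possibly vector-valued, is the set of $\xi\in\frac1N\mathbb Z/\mathbb Z$ at which $\hat f(\xi)=\mathbb E_zf(z)e(-\xi z)$ is nonzero.

Given a large integer $M$, put $N_i=M^{d_i}$. We write $\mathbb E_n$ for the average over the integers in $(M/20,M/10]$, and $\mathbb E_t$ for the normalized integral over this interval. For $f$ on $\mathbb Z_{N_1}$ and $g$ on $\mathbb Z_{N_2}$, set
$$B_{x,y}(f,g)=\mathbb E_n\,f(x+n^{d_1})\,g(y+n^{d_2}).$$

For $Q\ge1$, the set of *major arcs* $\mathfrak M^i_Q$ consists of all $\xi\in\frac1{N_i}\mathbb Z/\mathbb Z$ of the form
$$\xi=\theta+\beta,\qquad \theta=a/r,\quad (a,r)=1,\quad r\le Q,\quad|\beta|\le Q/N_i .$$
It is symmetric and has at most $3Q^3$ elements. If $Q\ge2$ and $M\ge Q^6$, this representation is unique, and we call $r$ the *denominator* of $\xi$. The orthogonal projection onto functions with spectrum in $\mathfrak M_Q^i$ is denoted by $\Pi_Q$.

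### 2.2. The bilinear Weyl inequality

The following is [KMPWW, Theorem 6.1] with $\mathbb K=\mathbb Z$, $k=2$, $p_1=p_2=2$, $C_1=C_2=1$ and the polynomials $-n^{d_i}$.

**Theorem 2.1.** *There is $c_0=c_0(d_1,d_2)\in(0,1)$ with the following property. Let $K,P\ge1$ and $F_1,F_2\in\ell^2(\mathbb Z^2)$. Suppose that, for some $j\in\{1,2\}$, the Fourier transform of $F_j$ in the $j$-th variable vanishes within distance $PK^{-d_j}$ of every fraction with denominator at most $P$. Then*
$$\sum_{x,y\in\mathbb Z}\big|\mathbb E_{K/2<n\le K}F_1(x+n^{d_1},y)F_2(x,y+n^{d_2})\big|\lesssim(P^{-c_0}+K^{-c_0})\|F_1\|_{\ell^2}\|F_2\|_{\ell^2}.$$

**Corollary 2.2.** *Let $1\le Q\le M$. Let $(f_y)_{y\in\mathbb Z_{N_2}}$ be functions on $\mathbb Z_{N_1}$, and let $(g_x)_{x\in\mathbb Z_{N_1}}$ be functions on $\mathbb Z_{N_2}$. Suppose that the spectra of all $f_y$ avoid $\mathfrak M^1_Q$, or that the spectra of all $g_x$ avoid $\mathfrak M^2_Q$. Then*
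$$\mathbb E_{x,y}|B_{x,y}(f_y,g_x)|\lesssim Q^{-c_0}\big(\mathbb E_y\|f_y\|_2^2\big)^{1/2}\big(\mathbb E_x\|g_x\|_2^2\big)^{1/2}.$$

*Proof.* For $Q<10^d$ use the Cauchy–Schwarz inequality. Otherwise regard $f_y(x)$ and $g_x(y)$ as periodic functions on $\mathbb Z^2$. Multiply both by $\varphi(x/\lambda)\varphi(y/\lambda)$, where $\varphi\ne0$ is a Schwartz function with compactly supported Fourier transform. The spectra are finite and the arcs are closed, so for large $\lambda$ Theorem 2.1 applies with $K=M/10$ and $P=10^{-d}Q$. Divide by $\lambda^2$ and let $\lambda\to\infty$. ∎

### 2.3. Exponential sums

For a reduced fraction $\theta=a/r$, a divisor $q$ of $r$, and $b\in\mathbb Z_q$, let $G^i_{\theta,q}(b)$ be the average of $e(\theta n^{d_i})$ over those $n\in\mathbb Z_r$ with $n\equiv b\pmod q$.

**Lemma 2.3.** *Let $Q\ge2$ and $M\ge Q^6$.*

*(a) If $|\phi|\le1$, $\phi$ has period $r\le Q^2$, and $|\beta_i|\le2Q/N_i$, then*
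$$\mathbb E_n\,\phi(n)e(\beta_1n^{d_1}+\beta_2n^{d_2})=\big(\mathbb E_{\mathbb Z_r}\phi\big)\,\mathbb E_t\,e(\beta_1t^{d_1}+\beta_2t^{d_2})+O(Q^3/M).$$

*(b) We have $\mathbb E_{b\in\mathbb Z_q}|G^i_{\theta,q}(b)|^2\lesssim\tau(r)(r/q)^{-1/d}$.*

*(c) Suppose that all frequencies of $g$ lie in $\mathfrak M^2_Q$ and have denominator $r$. Then, for all $y$ and all $E\ge1$,*
$$\mathbb E_n\,\mathbf 1_{(n,r)\le E}\,|g(y+n^{d})|^2\lesssim(2d)^{\omega(r)}E^d\|g\|_2^2 .$$

*Proof.* For (a), split $n$ into classes modulo $r$ and compare each sum with an integral. The phase has derivative $O(Q/M)$.

For (b), put $l=r/q$. The left-hand side equals $\mathbb E_{n,h\in\mathbb Z_r}e\big(\theta((n+qh)^{d_i}-n^{d_i})\big)$. If $d_i=1$, this is $\mathbf 1_{l=1}$. If $d_i\ge2$, the phase is a polynomial in $n$ of degree less than $d$. Its coefficient of $n^{d_i-1}$ is $ad_ih/l$, whose reduced denominator is at least $l/(d\,(l,h))$. By Hua's bound for complete sums [V, Theorem 7.1], the average over $n$ is $O(((l,h)/l)^{1/d})$. Finally, $\mathbb E_h(l,h)^{1/d}\le\tau(l)$.

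For (c), we first claim that
$$\#\{n'\in\mathbb Z_r:n'^d\equiv n^d \pmod r\}\le(2d)^{\omega(r)}(n,r)^d.\tag{2.4}$$
It suffices to take $r=p^j$ and $(n,r)=p^v$. If $dv\ge j$, the claim is trivial. Otherwise $n'=p^vn''$, where $n''$ is a unit modulo $p^{j-v}$ whose $d$-th power is prescribed modulo $p^{j-dv}$. There are at most $2d\,p^{(d-1)v}$ such units, and (2.4) follows.

By translation assume $y=0$. Write $g(z)=\sum_ae(az/r)g_a(z)$, where $g_a(z)=\sum_\beta\hat g(a/r+\beta)e(\beta z)$ is defined for real $z$. Expand the square and apply (a). Up to an error $O(Q^5M^{-1}\|g\|_2^2)$, the left-hand side of (c) equals
$$\mathbb E_t\,\mathbb E_{n\in\mathbb Z_r}\mathbf 1_{(n,r)\le E}\Big|\sum_ae(an^d/r)g_a(t^d)\Big|^2\le(2d)^{\omega(r)}E^d\sum_a\mathbb E_t|g_a(t^d)|^2 .$$
Here we used (2.4) and Parseval's identity on $\mathbb Z_r$. After the substitution $z=t^d$, the last sum is $\lesssim\sum_aN_2^{-1}\int_0^{N_2}|g_a|^2=\|g\|_2^2$. ∎

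## 3. A large sieve inequality for spread densities

### 3.1. A moment inequality

Let $\prod_p\Omega_p$ be a finite product of finite sets with uniform measure. Let $\mathbb E_p$ average out the coordinate $p$, and put $\Delta_p=I-\mathbb E_p$ and $\Delta_U=\prod_{p\in U}\Delta_p$. Each function has an orthogonal decomposition $g=\sum_Sg_S$, where $g_S=\Delta_S\prod_{p\notin S}\mathbb E_p\,g$. We say that $g$ has *degree at most $D$* if $g_S=0$ for $|S|>D$.

The next lemma is a crude form of the inequalities in [KLLM, KLiM]. We include its short proof.

**Lemma 3.1.** *Let $s\ge2$ be even and let $g$ have degree at most $D$. Then $\|g\|_s\le(2s)^DV(g)$, where*
$$V(g)=\max_{U}\max_{x_U}\|\Delta_Ug(x_U,\cdot)\|_2 .$$

*Proof.* Let $a$ be a vector, and $Z$ a mean-zero random vector, in a Hilbert space. Expand $\langle a+Z/s,a+Z/s\rangle^{s/2}$. The terms containing $Z$ exactly once have mean zero. For $j\ge2$ there are $\binom sj$ terms containing $Z$ exactly $j$ times, and each has modulus at most $s^{-j}(\|a\|^{s-2}\|Z\|^2+\|Z\|^s)$. Since $\sum_{j\ge2}\binom sjs^{-j}<1$, we get
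$$\mathbb E\|a+Z/s\|^s\le(\|a\|^2+\mathbb E\|Z\|^2)^{s/2}+\mathbb E\|Z\|^s.\tag{3.2}$$

Let $\mathcal T=\prod_p(\mathbb E_p+s^{-1}\Delta_p)$. We claim that every Hilbert-valued $h$ satisfies
$$\mathbb E\|\mathcal Th\|^s\le\sum_U\mathbb E_{x_U}\big(\mathbb E_{x_{U^c}}\|\Delta_Uh\|^2\big)^{s/2}.\tag{3.3}$$
We induct on the number of coordinates. Fix $p$, and let $\mathcal T'$ be the product over the other coordinates. By (3.2),
$$\mathbb E_p\|\mathcal Th\|^s\le(\mathbb E_p\|\mathcal T'h\|^2)^{s/2}+\mathbb E_p\|\mathcal T'\Delta_ph\|^s.$$
For the first term, apply the induction hypothesis to $h$, viewed as taking values in $L^2(\Omega_p)$. For the second, apply it to $\Delta_ph$ with $x_p$ fixed. These give the terms of (3.3) with $p\notin U$ and with $p\in U$, respectively.

Now take $h=\sum_Ss^{|S|}g_S$, so that $\mathcal Th=g$. For fixed $x_U$, the functions $g_S(x_U,\cdot)$ with $S\supseteq U$ are orthogonal. Hence
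$$\|g\|_s^s\le s^{Ds}V(g)^{s-2}\sum_U\|\Delta_Ug\|_2^2\le s^{Ds}V(g)^{s-2}\,2^D\|g\|_2^2 .$$
Since $\|g\|_2\le V(g)$, the lemma follows. ∎

### 3.2. The large sieve

Given $w$, call a positive integer *smooth* if all its prime factors are at most $w$, and *rough* if all of them exceed $w$. The integer $1$ is both.

**Proposition 3.4.** *Let $\kappa\in(0,1)$, let $s\ge2$ be even, and let $w\ge(32s^2)^{1/\kappa}$ and $1\le Q\le e^{s/2}$. Let $J$ be an arithmetic progression with smooth common difference and $|J|\ge2Q^{4s}$. Suppose that $u:J\to[0,e^s]$ and $K\ge1$ satisfy*
$$\mathbb E_{z\in J}\,u(z)\mathbf 1_{z\equiv b\ (\mathrm{mod}\ r)}\le Kr^{\kappa-1}$$
*for all $b$ and all rough $r\le Q^2$. If $F$ is a trigonometric polynomial whose frequencies are fractions with rough denominators at most $Q$, then*
$$\mathbb E_J\,u|F|^2\le100KQ^{4\kappa}\,\mathbb E_J|F|^2 .$$

*Proof.* Put $Z=Q^2$ and $D=\log Z/\log w$. Let $\mathcal N$ be the set of rough integers up to $Z$. Each has at most $D$ prime factors, counted with multiplicity. Let $\mathbb G=\mathbb Z/\mathrm{lcm}(\mathcal N)\mathbb Z$, viewed as a product over primes. All norms in this proof are taken on $\mathbb G$.

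**Step 1.** Let $g$ be a trigonometric polynomial whose frequencies have denominators in $\mathcal N$. It has at most $Z^2$ frequencies, so the moduli of its coefficients sum to at most $Z\|g\|_2$. For $j\in\{2,s\}$, each nonzero frequency of $|g|^j$ has a rough denominator at most $Z^j$. The corresponding character has average at most $Z^j/|J|$ on $J$, in modulus. Since $|J|\ge2Z^{2s}$, it follows that
$$\tfrac12\|g\|_j^j\le\mathbb E_J|g|^j\le2\|g\|_j^j,\qquad j\in\{2,s\}.\tag{3.5}$$

**Step 2.** Let $c_r(x)=\sum_{a\in\mathbb Z_r^\times}e(ax/r)$ be the Ramanujan sum. For $q\in\mathcal N$ and $b\in\mathbb Z_q$, define the real function
$$h^{q,b}(x)=\sum_{r:\ qr\in\mathcal N,\ (r,q)=1}\mathbb E_{z\in J}\,u(z)c_q(b-z)c_r(x-z),\qquad x\in\mathbb G.$$
It has degree at most $D$. Let $V=\max_{q,b}\|h^{q,b}\|_2$.

The operator $\Delta_U$ retains exactly those $r$ that are divisible by every prime in $U$. In particular it annihilates $h^{q,b}$ if a prime of $U$ divides $q$. Otherwise, by the multiplicativity of Ramanujan sums,
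$$\Delta_Uh^{q,b}(x_U,\cdot)=\sum_{q'}h^{qq',b'}.$$
Here $q'$ runs over the integers with set of prime factors $U$ and with $qq'\in\mathcal N$, while $b'\equiv b\pmod q$ and $b'\equiv x_U\pmod{q'}$. There are at most $\binom{\lfloor D\rfloor}{|U|}\le2^D$ terms. Thus Lemma 3.1 gives
$$\|h^{q,b}\|_s\le(4s)^DV.\tag{3.6}$$

**Step 3.** Let $g=h^{q,b}$ attain the maximum $V$. By orthogonality,
$$V^2=\mathbb E_{z\in J}\,u(z)c_q(b-z)g(z).$$
The weight $u(z)|c_q(b-z)|$ is at most $Ze^s\le e^{2s}$. Since $|c_q(x)|\le\sum_{j\mid q}j\mathbf 1_{j\mid x}$, its average on $J$ is at most $2^DKZ^\kappa$, and this bound is at least $1$. Hölder's inequality with this weight, together with (3.5) and (3.6), gives
$$V^2\le2^DKZ^\kappa\big(e^{2s}\mathbb E_J|g|^s\big)^{1/s}\le2e^2(8s)^DKZ^\kappa V.$$
Divide by $V$ and use (3.6) again. The function $h=h^{1,0}$ then satisfies
$$\|h\|_s\le2e^2(32s^2)^DKZ^\kappa\le2e^2KZ^{2\kappa}.$$

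**Step 4.** The frequencies of $|F|^2$ have denominators in $\mathcal N$, so $\mathbb E_Ju|F|^2=\mathbb E_{\mathbb G}h|F|^2$. Also $\|F\|_\infty^2\le Z\|F\|_2^2\le e^s\|F\|_2^2$. By Hölder's inequality and (3.5),
$$\mathbb E_Ju|F|^2\le e\|h\|_s\|F\|_2^2\le4e^3KQ^{4\kappa}\,\mathbb E_J|F|^2 .\qquad∎$$

## 4. Random grids in an extremal box

### 4.1. Parameters

Put $c_1=c_0/(32d^2)$ and $m=\lceil144/c_1\rceil$. Set
$$\kappa=3/m,\qquad\varepsilon=48/m\le c_1/3 .$$
Let $\eta\in(0,1/100)$ be a constant, to be chosen in Section 6. Implicit constants will not depend on $\eta$.

From now on $A$, $L$ and $M_0$ are as in Theorem 1.4. At the cost of increasing $C$, we may assume that $L$ is large in terms of $d_1,d_2,\eta$. Let $R$ be the least power of $2$ exceeding $\exp(4m^2L/c_0)$, and define
$$s=2\lceil\log R\rceil,\qquad w=(32s^2)^{1/\kappa},\qquad W=\prod_{p\le w}p^{\log_2R},$$
$$H=8R^6W,\qquad T=8H^2e^{mL}/\eta .$$
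Every smooth integer up to $R$ divides $W$. The quantities $s$, $w$ and $\log T$ are all at most $L^{O(1)}$.

### 4.2. The extremal box

For finite nonempty $X,Y\subset\mathbb Z$, define
$$\gamma(X,Y)=\Big(\mathbb E_{x_1,\dots,x_m\in X}\,\mathbb E_{y_1,\dots,y_m\in Y}\prod_{i,j\in[m]}\mathbf 1_A(x_i,y_j)\Big)^{1/m}\le1 .$$
This is the $L^m(Y^m)$ norm of $\mathbb E_{x\in X}\prod_j\mathbf 1_A(x,y_j)$, and there is a symmetric description with $X$ and $Y$ exchanged. By Hölder's inequality, $\gamma(X,Y)$ is at least the $m$-th power of the density of $A$ in $X\times Y$. By Minkowski's inequality, for any partitions $X=\bigsqcup X_i$ and $Y=\bigsqcup Y_j$,
$$\gamma(X,Y)\le\sum_{i,j}\frac{|X_i||Y_j|}{|X||Y|}\gamma(X_i,Y_j).\tag{4.1}$$

A *box of side $M$* is a set $(a+q^{d_1}[M^{d_1}])\times(b+q^{d_2}[M^{d_2}])$, where $q\in\mathbb Z_+$. Start with $[M_0^{d_1}]\times[M_0^{d_2}]$. Whenever the current box, of side $M$, contains a box of side at least $M/T$ on which $\gamma$ is larger by a factor exceeding $1+\eta$, pass to that box. Initially $\gamma\ge e^{-mL}$, so the process stops after at most $2mL/\eta$ steps. If $C$ is large enough, the side $M$ of the final box satisfies
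$$M\ge M_0\exp(-L^{C/2})\ge TR^{4s+100}.\tag{4.2}$$

The map $(x,y)\mapsto(a+q^{d_1}x,b+q^{d_2}y)$ sends boxes to boxes of the same side, and corners to corners. We may therefore assume that the final box is $[N_1]\times[N_2]$, with $N_i=M^{d_i}$, and discard the part of $A$ outside it. Write $\gamma=\gamma([N_1],[N_2])$, so that $\gamma\ge e^{-mL}$.

Choose $(\mathbf x,\mathbf y)\in[N_1]^m\times[N_2]^m$ uniformly among the tuples with $(x_i,y_j)\in A$ for all $i,j$. We denote probability and expectation over this *random grid* by $\mathbf P$ and $\mathbf E$. Given $\mathbf y$, the variables $x_1,\dots,x_m$ are independent and uniform on
$$X(\mathbf y)=\{x:(x,y_j)\in A\text{ for all }j\}.$$
Their conditional density on $[N_1]$ is $u_{\mathbf y}=N_1|X(\mathbf y)|^{-1}\mathbf 1_{X(\mathbf y)}$.

This fact, and everything in the rest of this section, also holds with the two coordinates exchanged.

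**Lemma 4.3.** *For every arithmetic progression $P\subseteq[N_1]$ with $|P|\ge N_1/H$, we have*
$$\mathbf E\big(\mathbb E_Pu_{\mathbf y}\big)^m\le(1+2\eta)^m .\tag{4.4}$$
*Moreover, $\mathbf P(\|u_{\mathbf y}\|_\infty>e^s)\le R^{-m}$.*

*Proof.* A given $\mathbf y$ has probability $\gamma^{-m}N_2^{-m}(|X(\mathbf y)|/N_1)^m$. Hence $\mathbf P(\|u_{\mathbf y}\|_\infty>e^s)\le(\gamma e^s)^{-m}\le R^{-m}$. The same formula shows that the left-hand side of (4.4) equals $(\gamma(P,[N_2])/\gamma)^m$.

Let $q\le2H$ be the common difference of $P$, and let $M'=\lceil M/T\rceil\le2M/T$. Cut $P$ into progressions of difference $q^{d_1}$ and length $M'^{d_1}$, with at most $(qM')^{d_1}$ points left over. Cut $[N_2]$ likewise, with $d_2$ in place of $d_1$. In each case the proportion left over is at most $4H^2/T$. The product of two full pieces is a box of side $M'$. By (4.1) and the stopping rule,
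$$\gamma(P,[N_2])\le(1+\eta)\gamma+8H^2/T\le(1+2\eta)\gamma.\qquad∎$$

Divide $[N_1]$ into $R^4$ intervals of nearly equal length, and each interval into residue classes modulo $W$. We call the resulting progressions *cells*, and write $J(z)$ for the cell containing $z$. Each cell $J$ has diameter at most $2N_1/R^4$, and $|J|\ge N_1/(4R^4W)\ge2R^{4s}$.

Let $K_J$ be the least number $K\ge1$ such that
$$\mathbb E_{z\in J}\,u_{\mathbf y}(z)\mathbf 1_{z\equiv b\ (\mathrm{mod}\ r)}\le Kr^{\kappa-1}$$
for all $b$ and all rough $r\le R^2$. The progression $P=J\cap(b+r\mathbb Z)$ has between $|J|/(2r)$ and $2|J|/r$ elements, so (4.4) applies to it. Bounding the maximum over $r$ and $b$ by a sum, and using $\kappa m=3$, we obtain
$$\mathbf E\,K_J^m\le1+2^m(1+2\eta)^m\sum_{r\ge1}r\cdot r^{-3}\lesssim1.\tag{4.5}$$

### 4.3. Resampling one coordinate

**Proposition 4.6.** *Let $2\le Q\le R$ and $\rho\in\{1,2\}$. Let $F$ be a function on $\mathbb Z_{N_1}$ with values in a finite-dimensional complex normed space. We allow $F$ to depend on all coordinates of the random grid except $x_1$. Assume that $\max_z\|F(z)\|\lesssim Q^{10}$, and that one of the following conditions holds.*

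*(i) The space is a Hilbert space, $\rho=2$, and the spectrum of $F$ lies in $\mathfrak M^1_Q$.*

*(ii) For some $r\le Q$, every frequency of $F$ lies within $2Q/N_1$ of a multiple of $1/r$.*

*Then*
$$\mathbf E\|F(x_1)\|^\rho\lesssim Q^\varepsilon\,\mathbf E\,\mathbb E_z\|F(z)\|^\rho+Q^{-10}.$$

*Proof.* Let $K=(\mathbb E_zK_{J(z)}^m)^{1/m}$. By Lemma 4.3 and (4.5), outside an event of probability $O(Q^{-30})$ we have
$$\|u_{\mathbf y}\|_\infty\le e^s\quad\text{and}\quad K\le Q^{30/m}.\tag{4.7}$$
The exceptional event contributes $O(Q^{-10})$.

Fix all coordinates except $x_1$ so that (4.7) holds. Put $u=u_{\mathbf y}$ and $\mathcal F=\mathbb E_z\|F(z)\|^\rho$. It suffices to show that $\mathbb E_zu(z)\|F(z)\|^\rho\lesssim Q^\varepsilon\mathcal F$.

The function $F$ has $O(Q^3)$ Fourier coefficients, each of norm at most $\mathcal F^{1/\rho}$. In particular $\max\|F\|^\rho\lesssim Q^6\mathcal F$. Write each frequency as $\theta_0+\theta+\beta$, where $W\theta_0\in\mathbb Z$, the fraction $\theta$ has rough denominator at most $Q$, and $|\beta|\le2Q/N_1$.

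On a cell $J$, the factor $e((\theta_0+\beta)z)$ varies by $O(Q/R^4)=O(Q^{-3})$. Freeze these factors at one point of $J$. This gives a trigonometric polynomial $F_J$ with rough denominators such that $\|F-F_J\|\lesssim\mathcal F^{1/\rho}$ on $J$. We claim that
$$\mathbb E_J\,u\|F_J\|^\rho\lesssim K_JQ^{4\kappa}\,\mathbb E_J\|F_J\|^\rho .$$
In case (i) this is Proposition 3.4, applied to each coordinate in an orthonormal basis. In case (ii) the function $F_J$ is periodic modulo the rough part of $r$, and the claim follows from the definition of $K_J$.

Hence $\mathbb E_Ju\|F\|^\rho\lesssim K_JQ^{4\kappa}(\mathbb E_J\|F\|^\rho+\mathcal F)$. Averaging over cells and applying Hölder's inequality, we get
$$\mathbb E_z\,u\|F\|^\rho\lesssim KQ^{4\kappa}\mathcal F^{1-1/m}(Q^6\mathcal F)^{1/m}\le Q^{48/m}\mathcal F.\qquad∎$$

## 5. The relative bilinear Weyl inequality

We now prove a version of Corollary 2.2 in which the uniform point $(x,y)$ is replaced by the point $(x_1,y_1)$ of the random grid.

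**Theorem 5.1.** *Let $2\le Q\le R$. Let $(f_y)_{y\in[N_2]}$ and $(g_x)_{x\in[N_1]}$ be real-valued functions with spectra in $\mathfrak M^1_Q$ and $\mathfrak M^2_Q$, respectively. Assume that all their Fourier coefficients have modulus at most $1$, and that*
$$\mathbf E\|f_{y_1}\|_2^2+\mathbf E\|g_{x_1}\|_2^2\lesssim Q^\varepsilon .$$
*Suppose that the spectra of all $f_y$ avoid $\mathfrak M^1_{Q/2}$, or that the spectra of all $g_x$ avoid $\mathfrak M^2_{Q/2}$. Then*
$$|\mathbf E\,B_{x_1,y_1}(f_{y_1},g_{x_1})|\lesssim Q^{-c_1}.$$

### 5.1. A single pair of denominators

**Lemma 5.2.** *In the setting of Theorem 5.1, suppose also that all frequencies of all $f_y$ have denominator $r_1$, and that all frequencies of all $g_x$ have denominator $r_2$. Put $\sigma_1^2=\mathbf E\|f_{y_1}\|_2^2+Q^{-1}$ and $\sigma_2^2=\mathbf E\|g_{x_1}\|_2^2$. Then*
$$|\mathbf E\,B_{x_1,y_1}(f_{y_1},g_{x_1})|\lesssim Q^{2\varepsilon-c_0/(2d)}\sigma_1\sigma_2 .$$

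*Proof.* Let $\Xi_i$ be the set of frequencies in $\mathfrak M_Q^i$ with denominator $r_i$. For one index $i$ for which the avoidance hypothesis holds, remove $\mathfrak M^i_{Q/2}$ from $\Xi_i$. Let $\mathcal H_i$ be the space of functions with spectrum in $\Xi_i$. Then $f_y\in\mathcal H_1$ and $g_x\in\mathcal H_2$. Moreover, Corollary 2.2, with $Q/2$ in place of $Q$, applies to arbitrary families in these two spaces.

Define $S_{x,y}:\mathcal H_1\to\mathcal H_2$ by
$$S_{x,y}f(z)=\sum_{\xi\in\Xi_2}\mathbb E_n\,f(x+n^{d_1})\,e\big(\xi(z-y-n^{d_2})\big).$$
Since $\Xi_2$ is symmetric, this operator preserves real functions, and $\langle S_{x,y}f,\bar g\rangle=B_{x,y}(f,g)$ for $g\in\mathcal H_2$.

Put $E=Q^{c_0/d}$. Split $S=S'+S''$ by inserting $\mathbf 1_{(n,r_2)\le E}$ and $\mathbf 1_{(n,r_2)>E}$ in the average. Let
$$\Phi=\mathbf E[\,S_{x_1,y_1}f_{y_1}\mid\mathbf x\,],$$
and define $\Phi'$ and $\Phi''$ in the same way from $S'$ and $S''$. These are real elements of $\mathcal H_2$ that depend only on $\mathbf x$.

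The quantity to be estimated equals $\mathbf E\langle\Phi,g_{x_1}\rangle$. It therefore suffices to prove that
$$\mathbf E\|\Phi\|_2^2\lesssim Q^{3\varepsilon-c_0/d}\sigma_1^2.\tag{5.3}$$
Expanding $\|\Phi-\Phi'\|_2^2$ gives
$$\|\Phi\|_2^2\le\|\Phi''\|_2^2+2\langle\Phi,\Phi'\rangle.\tag{5.4}$$

Since $|\Xi_i|\le3Q^2$, we have $|f_y|\le3Q^2$, and the functions $Sf_y$, $S'f_y$, $S''f_y$ are bounded by $9Q^4$. This verifies the size condition of Proposition 4.6 in each application below.

**Step 1.** As $\Phi''$ depends only on $\mathbf x$,
$$\mathbf E\|\Phi''\|_2^2=\mathbf E\,\mathbb E_n\,\mathbf 1_{(n,r_2)>E}\,f_{y_1}(x_1+n^{d_1})\,\Phi''(y_1+n^{d_2}).$$
Apply the Cauchy–Schwarz inequality. Then use Proposition 4.6(i) to resample $x_1$ in the first factor and $y_1$ in the second. In both cases the Hilbert space is that of functions of $n$. Since $\mathbb E_n\mathbf 1_{(n,r_2)>E}\lesssim\tau(r_2)/E$, we obtain
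$$\mathbf E\|\Phi''\|_2^2\lesssim\big(Q^{2\varepsilon}E^{-1}\sigma_1^2\big)^{1/2}\big(Q^\varepsilon\mathbf E\|\Phi''\|_2^2+Q^{-10}\big)^{1/2}.$$
Here and below, errors $Q^{-10}$ are absorbed using $\sigma_1^2\ge Q^{-1}$. It follows that
$$\mathbf E\|\Phi''\|_2^2\lesssim Q^{3\varepsilon-c_0/d}\sigma_1^2.\tag{5.5}$$

**Step 2.** For every $x\in\mathbb Z_{N_1}$ put
$$g'_x=S'_{x,y_2}f_{y_2}\in\mathcal H_2.$$
This family depends on the grid only through $y_2$. By duality, the Cauchy–Schwarz inequality and Lemma 2.3(c), we have $\|g'_x\|_2^2\lesssim Q^\varepsilon E^d\,\mathbb E_n|f_{y_2}(x+n^{d_1})|^2$. Averaging over $x$ gives
$$\mathbb E_x\|g'_x\|_2^2\lesssim Q^{\varepsilon+c_0}\|f_{y_2}\|_2^2.\tag{5.6}$$

Since $y_1$ and $y_2$ are independent and identically distributed given $\mathbf x$,
$$\mathbf E\langle\Phi,\Phi'\rangle=\mathbf E\,B_{x_1,y_1}(f_{y_1},g'_{x_1}).$$
The function $x\mapsto B_{x,y_1}(f_{y_1},g'_x)$ is determined by $y_1$ and $y_2$, and its spectrum lies in $\Xi_1+\Xi_1$. Proposition 4.6(ii), with $\rho=1$, therefore gives
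$$|\mathbf E\langle\Phi,\Phi'\rangle|\lesssim Q^\varepsilon\,\mathbf E\big[\|f_{y_1}\|_2\,\Gamma(y_1)\big]+Q^{-10},\tag{5.7}$$
where
$$\Gamma(y)=\max_{f\in\mathcal H_1,\ \|f\|_2\le1}\mathbb E_x|B_{x,y}(f,g'_x)|.$$

**Step 3.** Fix $y_2$. For every $y\in\mathbb Z_{N_2}$, choose $f'_y\in\mathcal H_1$ with $\|f'_y\|_2\le\Gamma(y)$ and $\mathbb E_x|B_{x,y}(f'_y,g'_x)|=\Gamma(y)^2$. Corollary 2.2 gives
$$\mathbb E_y\Gamma(y)^2\lesssim Q^{-c_0}\big(\mathbb E_y\Gamma(y)^2\big)^{1/2}\big(\mathbb E_x\|g'_x\|_2^2\big)^{1/2}.$$
By (5.6), it follows that $\mathbb E_y\Gamma(y)^2\lesssim Q^{\varepsilon-c_0}\|f_{y_2}\|_2^2$.

Now $\Gamma(y)$ is the norm of the operator $f\mapsto(B_{x,y}(f,g'_x))_x$ from $\mathcal H_1$ to $L^1(\mathbb Z_{N_1})$. As a function of $y$, this operator has spectrum in $\Xi_2$. It depends on the grid only through $y_2$. So we may resample $y_1$ by Proposition 4.6(ii), with $\rho=2$, and obtain
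$$\mathbf E\,\Gamma(y_1)^2\lesssim Q^{2\varepsilon-c_0}\sigma_1^2 .$$
By (5.7) and the Cauchy–Schwarz inequality, $|\mathbf E\langle\Phi,\Phi'\rangle|\lesssim Q^{2\varepsilon-c_0/2}\sigma_1^2$. Since $d\ge2$, this bound together with (5.4) and (5.5) proves (5.3). ∎

### 5.2. Summation over denominators

*Proof of Theorem 5.1.* Decompose $f_y=\sum_{r_1\le Q}f_y^{r_1}$ and $g_x=\sum_{r_2\le Q}g_x^{r_2}$ according to denominators. Both decompositions are orthogonal, and all the pieces are real.

For a pair $(r_1,r_2)$, write $r_i=ql_i$, where $q$ is the greatest common divisor. Put $E_0=Q^{c_0/(8d)}$. Call the pair *near* if $l_1,l_2\le E_0$, and *far* otherwise.

**Step 1.** Each $r_1$ belongs to at most $E_0^2$ near pairs, and so does each $r_2$. By Lemma 5.2 and the Cauchy–Schwarz inequality, the near pairs contribute
$$\lesssim E_0^2Q^{2\varepsilon-c_0/(2d)}\big(\mathbf E\|f_{y_1}\|_2^2+1\big)^{1/2}\big(\mathbf E\|g_{x_1}\|_2^2\big)^{1/2}\lesssim Q^{3\varepsilon-c_0/(4d)}\le Q^{-c_1}.$$

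**Step 2.** The far pairs form two families. One is given by $l_1>E_0$, and the other by $l_1\le E_0<l_2$. Each is defined by conditions of the form $l_1\in\mathcal L_1$, $l_2\in\mathcal L_2$. Fix one of the families.

Let $\theta_1,\theta_2$ have denominators $r_1,r_2$. For a uniform residue $n$ modulo $r_1r_2$, its reductions modulo $r_1$ and $r_2$ are independent given its reduction modulo $q$. Hence
$$\mathbb E_{n\in\mathbb Z_{r_1r_2}}e(\theta_1n^{d_1}+\theta_2n^{d_2})=\mathbb E_{b\in\mathbb Z_q}G^1_{\theta_1,q}(b)\,G^2_{\theta_2,q}(b).\tag{5.8}$$

For $q,j\in\mathbb Z_+$ with $qj\le Q$, define
$$F^1_{q,j}(z;b,t)=\sum_{l\in\mathcal L_1,\ j\mid l}\ \sum_{\substack{\xi=\theta+\beta\in\mathfrak M^1_Q\\ \text{with denominator }ql}}\hat f_{y_1}(\xi)\,e(\xi z)\,G^1_{\theta,q}(b)\,e(\beta t^{d_1}).$$
Define $F^2_{q,j}$ in the same way from $g_{x_1}$, $\mathcal L_2$, $\mathfrak M^2_Q$, $G^2$ and $d_2$.

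Expand both inputs of $B_{x_1,y_1}$ in Fourier series, and apply Lemma 2.3(a) and (5.8). Detect the condition $(l_1,l_2)=1$ with the Möbius function $\mu$. The contribution of our family becomes
$$\mathbf E\sum_{q,j}\mu(j)\,\mathbb E_{b\in\mathbb Z_q}\mathbb E_t\,F^1_{q,j}(x_1;b,t)\,F^2_{q,j}(y_1;b,t)+O(Q^9/M).\tag{5.9}$$

View $F^i(z)$ as a vector with Hilbert norm $\|F^i(z)\|^2=\sum_{q,j}\mathbb E_b\mathbb E_t|F^i_{q,j}(z;b,t)|^2$. Then $\|F^i(z)\|\lesssim Q^4$. Let $\delta_i=E_0^{-1/d}$ if $\mathcal L_i\subseteq(E_0,\infty)$, and let $\delta_i=1$ otherwise. A frequency with denominator $r$ occurs for at most $\tau(r)^2$ pairs $(q,j)$. Parseval's identity in $z$ and Lemma 2.3(b) therefore give
$$\mathbb E_z\|F^1(z)\|^2\lesssim Q^\varepsilon\delta_1\|f_{y_1}\|_2^2,\qquad\mathbb E_z\|F^2(z)\|^2\lesssim Q^\varepsilon\delta_2\|g_{x_1}\|_2^2 .$$

By Proposition 4.6(i), we have $\mathbf E\|F^1(x_1)\|^2\lesssim Q^{3\varepsilon}\delta_1$ and $\mathbf E\|F^2(y_1)\|^2\lesssim Q^{3\varepsilon}\delta_2$. By the Cauchy–Schwarz inequality and (4.2), the expression (5.9) has modulus
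$$\lesssim Q^{3\varepsilon}E_0^{-1/(2d)}=Q^{3\varepsilon-2c_1}\le Q^{-c_1}.\qquad∎$$

## 6. The relative circle method: proofs of the main theorems

### 6.1. The weighted count

Let $\pi(x,y)=N_1N_2\,\mathbf P(x_1=x,\ y_1=y)$. This density is supported on $A$ and is bounded by $\gamma^{-m}\le e^{m^2L}$. Let $\pi_1(x)=\mathbb E_y\pi(x,y)$ and $\pi_2(y)=\mathbb E_x\pi(x,y)$, and put
$$\mathcal X_i=\{z\in[N_i]:z\le9N_i/10,\ \pi_i(z)\ge1/100\}.$$
Applying (4.4) to the last tenth of $[N_1]$ shows that $\mathbf P(x_1\notin\mathcal X_1)\le1/8$. The same holds for $y_1$ and $\mathcal X_2$. Thus
$$\mathbf P(x_1\in\mathcal X_1,\ y_1\in\mathcal X_2)\ge3/4.\tag{6.1}$$

Define $f_y=\pi(\cdot,y)/\pi_2(y)$ for $y\in\mathcal X_2$, and $g_x=\pi(x,\cdot)/\pi_1(x)$ for $x\in\mathcal X_1$. For other indices, let these functions be zero. All of them are nonnegative and bounded by $100e^{m^2L}$, and their Fourier coefficients have modulus at most $1$. For $y\in\mathcal X_2$, the function $f_y=\mathbf E[u_{\mathbf y}\mid y_1=y]$ is the conditional density of $x_1$ given $y_1=y$. The function $g_x$ has the symmetric description.

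Put
$$\Lambda=\mathbf E\,B_{x_1,y_1}(f_{y_1},g_{x_1}),\qquad\Lambda_Q=\mathbf E\,B_{x_1,y_1}(\Pi_Qf_{y_1},\Pi_Qg_{x_1}).$$
We will show that $\Lambda\ge1/2$.

### 6.2. Minor arcs

Write $B(f,g)-B(\Pi_Rf,\Pi_Rg)=B(f-\Pi_Rf,g)+B(\Pi_Rf,g-\Pi_Rg)$. Bounding $\pi$ by its maximum and applying Corollary 2.2, we get
$$|\Lambda-\Lambda_R|\lesssim e^{3m^2L}R^{-c_0}\le e^{-L}.\tag{6.2}$$

### 6.3. Major arcs

Let $2\le Q\le R$ and $X=\mathbf E\|\Pi_Qf_{y_1}\|_2^2$. Since $f_{y_1}$ is either zero or the conditional density of $x_1$, we have $X=\mathbf E(\Pi_Qf_{y_1})(x_1)$. By the Cauchy–Schwarz inequality and Proposition 4.6(i), $X\lesssim(Q^\varepsilon X+1)^{1/2}$. Hence $X\lesssim Q^\varepsilon$. The same bound holds for $\mathbf E\|\Pi_Qg_{x_1}\|_2^2$.

Theorem 5.1 therefore applies to each of the pairs
$$\big((\Pi_Q-\Pi_{Q/2})f_y,\ \Pi_Qg_x\big)\quad\text{and}\quad\big(\Pi_{Q/2}f_y,\ (\Pi_Q-\Pi_{Q/2})g_x\big).$$
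This gives $|\Lambda_Q-\Lambda_{Q/2}|\lesssim Q^{-c_1}$. Summing over dyadic $Q$, we find that every power of two $Q_0\le R$ satisfies
$$|\Lambda_R-\Lambda_{Q_0}|\lesssim Q_0^{-c_1}.\tag{6.3}$$

Now assume also that $Q_0\le w$. Let $\bar u_{\mathbf y}(z)=\mathbb E_{J(z)}u_{\mathbf y}$. This function has mean $1$, and $\mathbf E\|\bar u_{\mathbf y}\|_2^2\le(1+2\eta)^2$ by (4.4). Hence $\mathbf E\|\bar u_{\mathbf y}-1\|_2\le3\sqrt\eta$.

Each $\xi\in\mathfrak M^1_{Q_0}$ has denominator dividing $W$, so $e(\xi z)$ varies by $O(R^{-3})$ on each cell. For $\xi\ne0$ it follows that
$$\mathbf E|\hat f_{y_1}(\xi)|\le\mathbf E|\hat u_{\mathbf y}(\xi)|\lesssim\sqrt\eta+R^{-3}.$$
The same holds for $g_{x_1}$. In the Fourier expansion of $\Lambda_{Q_0}$, the term with both frequencies zero is the probability in (6.1). There are $O(Q_0^6)$ other terms, so
$$\Lambda_{Q_0}\ge3/4-O\big(Q_0^6(\sqrt\eta+R^{-3})\big).\tag{6.4}$$

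### 6.4. All together

*Proof of Theorem 1.4.* The implicit constants in (6.2)–(6.4) depend only on $d_1,d_2$. Choose $Q_0$ large, then $\eta$ small, and then take $L$ large. We obtain $\Lambda\ge1/2$. Explicitly,
$$\Lambda=\mathbb E_{x,y}\,\mathbb E_n\,\pi(x,y)\,f_y(x+n^{d_1})\,g_x(y+n^{d_2}).$$

In a nonzero term we have $x\in\mathcal X_1$ and $y\in\mathcal X_2$. Since $n^{d_i}\le N_i/10$, there is no wraparound modulo $N_i$. So the three points (1.1) lie in $A$.

Every term is at most $10^4e^{3m^2L}$. Hence $A$ contains $\gtrsim e^{-3m^2L}M^{d_1+d_2+1}$ corners. By (4.2), this is at least $\exp(-L^C)M_0^{d_1+d_2+1}$. ∎

*Proof of Theorem 1.3.* Let $c=1/(2C)$, with $C$ from Theorem 1.4, and let $M_0=\lfloor N^{1/d}\rfloor$. For $z\in\mathbb Z^k$, put
$$A_z=\{(x,y)\in[M_0^{d_1}]\times[M_0^{d_2}]:z+xv_1+yv_2\in A\}.$$
Then $\sum_z|A_z|=M_0^{d_1+d_2}|A|$, and only $O_{k,v_1,v_2}(N^k)$ of the sets $A_z$ are nonempty. For large $N$, some $A_z$ therefore has density at least $e^{-L}$ with $L=2(\log N)^c$, and moreover $M_0\ge\exp(L^C)$. By Theorem 1.4, this set contains a corner. Its image under $(x,y)\mapsto z+xv_1+yv_2$ is the required configuration. ∎
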